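\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\AG}{\operatorname{AG}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\title{Functions determining at most $p-2p^{7/8}$ directions\\
over a prime field}
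\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\vspace{-2em}
\begin{abstract}
Let $p$ be an odd prime. We describe the functions $f\colon\F\to\F$
whose graph leaves $t\ge2p^{7/8}$ of the $p+1$ directions undetermined.
If such a graph is not a line, then it lies on at most $(p-1)/t$
concurrent lines, and after a translation every monomial $x^{k+1}$ of
$f$ satisfies $\gcd(k,p-1)\ge t$. For large $p$, it follows that every
set of $p$ points determining at most $(1-\varepsilon)p$ directions is
affinely equivalent to the graph of a cyclotomic function of index at
most $1/\varepsilon$. This gives all limiting values of the proportion
of determined directions. Those below $1$ form an increasing sequence
$0,\frac12,\frac23,\frac34,\frac79,\frac45,\frac56,\ldots$ of rational
numbers. The theorems of R\'edei and Megyesi, of Lov\'asz and Schrijver,
and of G\'acs cover the range up to $2(p-1)/3$ directions. Along the way
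we confirm a conjecture of Ball and G\'acs. The proof combines the
Cayley--Bacharach property, Weil's bounds, and the reduction of
multiplicative characters modulo $p$.
\end{abstract}

\section{Introduction}
Throughout, $p$ is an odd prime and $\F$ is the field with $p$ elements.
A \emph{direction} of the affine plane $\AG(2,p)$ is a point of its line
at infinity $\ell_\infty$, or equivalently a slope in
$\F\cup\{\infty\}$. For a point set $U$, let $D_U$ consist of the
directions of the lines containing at least two points of $U$. These
directions are said to be \emph{determined} by $U$. We consider
\emph{$p$-sets}, meaning sets of exactly $p$ points, and write
\[
T=\ell_\infty\setminus D_U,\qquad t=|T|=p+1-|D_U|.
\]
If $\tau\in T$, then every line with direction $\tau$ contains exactly
one point of $U$. When $\tau$ is made vertical, $U$ becomes the graph of
a function $f$, and $t-1$ is the number of $c\in\F$ for which $f(x)+cx$
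permutes $\F$. R\'edei's direction problem asks which values $|D_U|$ can
take, and for which sets.

The basic examples come from multiplicative subgroups. Let $n\mid p-1$.
A function $f$ is \emph{cyclotomic of index $n$} if $f(0)=0$ and
$f(x)/x$ is constant on each coset of the subgroup of index $n$ in
$\F^*$. Equivalently,
\[
f(x)=x\,g\bigl(x^{(p-1)/n}\bigr)
\]
for a polynomial $g$. Index one gives the lines through the origin, and
$x^{(p+1)/2}$ has index two. In Megyesi's example, $f(x)=x$ on the
subgroup of index $n\ge2$ and $f(x)=0$ elsewhere; here $t=(p-1)/n$
(Lemma~\ref{lem:count}). We show that cyclotomic functions account for
every $p$-set with many undetermined directions.

\begin{theorem}\label{thm:main}
Let $U$ be the graph of a function $f\colon\F\to\F$. Suppose that $U$ is
not a line and that
\[
t=p+1-|D_U|\ge2p^{7/8}.
\]
Then there is a point $O=(a,f(a))$ of $U$ with the following properties.
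\begin{enumerate}[label=(\roman*)]
\item Every line joining $O$ to another point of $U$ contains at least
$t$ points of $U\setminus\{O\}$. In particular, $U$ lies on at most
$(p-1)/t$ concurrent lines.
\item There are coefficients $c_k\in\F$ such that
\[
f(x+a)-f(a)=\sum_{\substack{0\le k\le p-2\\ \gcd(k,p-1)\ge t}}c_kx^{k+1}.
\]
Thus this function is a sum of cyclotomic functions, each of index at
most $(p-1)/t$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:dense}
For every $\varepsilon>0$ there is an effectively computable
$p_0(\varepsilon)$ with the following property. If $p>p_0(\varepsilon)$
and a $p$-set $U\subseteq\AG(2,p)$ satisfies
\[
|D_U|\le(1-\varepsilon)p,
\]
then $U$ is affinely equivalent to the graph of a cyclotomic function of
index at most $1/\varepsilon$.
\end{theorem}

Theorem~\ref{thm:dense} reduces the possible sizes of $D_U$ to a finite
question that does not involve $p$. A \emph{pattern of index $n$} is a
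partition $\cA=(A_1,\ldots,A_d)$ of $\Z_n=\Z/n\Z$ into nonempty parts,
such that no nonzero translation fixes all the parts. Let $\rho(\cA)$ be
the proportion of vectors $(\lambda_1,\ldots,\lambda_d)\in\Z_n^d$ for
which the translates $\lambda_j+A_j$ are pairwise disjoint.

\begin{theorem}\label{thm:spectrum}
The limits of $|D_U|/p$ along sequences of $p$-sets with $p\to\infty$
are exactly $1$ and the numbers $1-\rho(\cA)$, where $\cA$ is a pattern.
The latter form an increasing sequence tending to $1$, which begins
\[
0,\quad\frac12,\quad\frac23,\quad\frac34,\quad\frac79,\quad
\frac45,\quad\frac56.
\]
For large $p$, a noncollinear $p$-set with $|D_U|\le0.83p$ is affinely
equivalent to one of the following:
\begin{enumerate}[label=(\roman*)]
\item a cyclotomic graph on two lines, of least index
$n\in\{2,3,4,5\}$, with $|D_U|=p+1-(p-1)/n$;
\item a cyclotomic graph of index $3$ on three lines, with
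$|D_U|=7p/9+O(\sqrt p)$.
\end{enumerate}
\end{theorem}

The length of the gap above $(p+3)/2$ depends on the divisors of $p-1$.

\begin{corollary}\label{cor:gap}
Let $p>3$, and let $\nu$ be the least divisor of $p-1$ greater than $2$.
There is no $p$-set with
\[
\frac{p+3}2<|D_U|<p+1-\max\Bigl\{\frac{p-1}{\nu},\,2p^{7/8}\Bigr\}.
\]
\end{corollary}

If the maximum is $(p-1)/\nu$, then Megyesi's example attains the upper
endpoint, so the gap is known exactly. At the other extreme, there are
infinitely many $p$ for which $(p-1)/2$ has no prime factor below
$p^{1/4}$ \cite[Lemma~1]{HB}. For these primes the gap reaches
$p+1-2p^{7/8}$.

Megyesi's example also shows that the bound $t$ is sharp in both parts of
Theorem~\ref{thm:main}. We do not claim that the exponent $7/8$ is best
possible, but it cannot be lowered below $1/2$; see the remark at the end
of the paper. Through the correspondence $U\mapsto U\cup D_U$,
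Theorem~\ref{thm:main} describes the minimal blocking sets of R\'edei
type in $\operatorname{PG}(2,p)$ with at most $2p+1-2p^{7/8}$ points.

Our results concern large prime fields. The hypothesis of
Theorem~\ref{thm:main} forces $p>4^8$, and the theorem goes beyond the
known range once $p$ exceeds about $6^8$. Its statement is false over
proper extension fields, as affine Baer subplanes show, and we do not
treat those fields.

\subsection*{Historical background}
R\'edei and Megyesi proved that a noncollinear $p$-set determines at
least $(p+3)/2$ directions \cite{Redei}. Lov\'asz and Schrijver showed
that the graph of $x^{(p+1)/2}$ is the only extremal set, up to affine
equivalence \cite{LS}. G\'acs proved that every other noncollinear
$p$-set determines at least $\lfloor2(p-1)/3\rfloor+1$ directions
\cite{Gacs03}. To our knowledge, no general classification was available
beyond that point. Sz\H onyi classified the examples lying on two lines
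\cite{Szonyi}. Examples with about $7p/9$ directions were found by
G\'acs \cite{Gacs99}, and Harrach and Mengy\'an studied the sets obtained
by placing cosets of a subgroup on several lines \cite{HM}. Thus the
examples in our theorems are known; what we prove is that there are no
others.

Ball and G\'acs \cite{BG} conjectured that a graph with many vanishing
power sums lies on a curve of low degree. They proved this when the
predicted degree is one or two. We observe that their conjecture follows
from a known result on plane sets with the Cayley--Bacharach property
(Lemma~\ref{lem:CB} and Corollary~\ref{cor:BG}). That result goes back to
the work of Ellia and Peskine \cite{EP}; see Lopez and Pirola \cite{LP}
and Banerjee \cite[Proposition~2.1]{Banerjee}. We include a proof valid
in every characteristic. Hilbert functions of plane point sets also occur
in the recent work of Deng, Li, and Zhang on the cylinder conjecture
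\cite{DLZ}.

Over a field of odd order $q$, the $q$-sets with fewer than $(q+3)/2$
directions are linear over a subfield \cite{BBBSS,Ball}. The sets with
exactly $(q+3)/2$ directions were classified by G\'acs, Lov\'asz, and
Sz\H onyi for $q=p^2$ \cite{GLS}, and by Csajb\'ok for all odd $q$
\cite{Csajbok}. Both papers also establish a gap above this value, and
the second was the starting point for the present work. Sziklai has
since extended the Lov\'asz--Schrijver theorem to sets of odd size less
than $p$ \cite{Sziklai}. Further background can be found in
\cite{DeBeule}.

\subsection*{Outline of the proof}
Every polynomial of degree less than $t$ sums to zero over $U$
(Lemma~\ref{lem:moments}). This places $U$ on a curve $C$ of degree about
$p/t$ at most, each component of which carries many points of $U$
(Lemma~\ref{lem:curve}). Power sums alone cannot give more, since the
graph of any polynomial of small degree also has many vanishing power
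sums. The remaining steps use the exact statement that a line with
direction in $T$ contains one point of $U$.

Suppose that a component of $C$ is not a line. We project it from each
point of $U$ and count the rational points above a direction $\tau$. For
$\tau\in T$ the total is too small by a definite amount. On the other
hand, almost all pairs of these projections have an irreducible fibre
product (Lemma~\ref{lem:pairs}), so the total has small variance. Hence
$C$ is a union of lines (Proposition~\ref{prop:lines}).

The indicator function of $U$ on one of these lines is then expressed
through convolutions, one for each of the other lines. A triple
correlation of these functions shows that the lines are concurrent
(Proposition~\ref{prop:concurrent}). The problem now concerns partitions
of $\F^*$. Reduction modulo $p$ shows that characters of large order do
not occur in them (Lemma~\ref{lem:order}). Section~\ref{sec:completion}
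counts the directions of cyclotomic graphs and completes the proofs.

Besides standard facts about algebraic curves and about primes, we use
Weil's theorem in the following two forms.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} An absolutely irreducible reduced projective curve over
$\F$ of arithmetic genus $\pi$ has $N$ rational points, where
$|N-p-1|\le2\pi\sqrt p$ \cite{AP}.
\item\label{W2} A \emph{character based at} $o\in\F$ is a function
$x\mapsto\chi(x-o)$, where $\chi$ is a multiplicative character and
$\chi(0)=0$. A \emph{character based at} $\infty$ is an additive
character of $\F$. If $\theta_1,\ldots,\theta_k$ are nontrivial
characters based at $k\ge1$ distinct points, then
$\bigl|\sum_{x\in\F}\theta_1(x)\cdots\theta_k(x)\bigr|\le(k-1)\sqrt p$
\cite{Weil}.
\end{enumerate}

\section{Power sums and a curve of low degree}\label{sec:curve}
Let $K$ be an algebraic closure of $\F$. The first lemma is the usual
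power sum argument.

\begin{lemma}[cf.~\cite{LS,BG}]\label{lem:moments}
If $U$ is a noncollinear $p$-set, then $\sum_{P\in U}g(P)=0$ for every
$g\in K[x,y]$ of degree at most $t-1$.
\end{lemma}
\begin{proof}
Since $|D_U|\ge3$, we have $t\le p-2$. Constants sum to zero because
$|U|=p$. For $1\le k\le t-1$, consider the binary form
\[
\sum_{(x,y)\in U}(\alpha x+\beta y)^k
=\sum_{i=0}^k\binom ki\alpha^i\beta^{k-i}\sum_{(x,y)\in U}x^iy^{k-i}.
\]
If the line $\alpha x+\beta y=0$ of $\AG(2,p)$ has direction in $T$, then
the left side is $\sum_{u\in\F}u^k=0$. The form therefore has $t>k$
projective zeros and vanishes identically. As $k<p$, the binomial
coefficients are nonzero.
\end{proof}

\begin{lemma}[cf.~\cite{EP,LP} and {\cite[Proposition~2.1]{Banerjee}}]
\label{lem:CB}
Let $\Gamma\subseteq K^2$ be finite and nonempty, and let $r\ge0$.
Suppose that there are nonzero weights $c_P\in K$ such that
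\begin{equation}\label{eq:CB}
\sum_{P\in\Gamma}c_Pg(P)=0\qquad\text{whenever }\deg g\le r.
\end{equation}
If $s$ is a positive integer and $|\Gamma|<s(r+3-s)$, then $\Gamma$ lies
on a curve of degree less than $s$.
\end{lemma}
\begin{proof}
Let $V_k$ be the space of polynomials of degree at most $k$, let $I_k$ be
the subspace of those vanishing on $\Gamma$, and put
$h(k)=\dim V_k/I_k$. Set $a=\lceil r/2\rceil$ and $b=\lfloor r/2\rfloor$.
By \eqref{eq:CB}, the images of $V_a$ and $V_b$ in $K^\Gamma$ are
orthogonal for the nondegenerate form
$(u,v)\mapsto\sum_Pc_Pu(P)v(P)$. Hence
\begin{equation}\label{eq:hilbert}
h(a)+h(b)\le|\Gamma|<s(r+3-s).
\end{equation}
If $I_a=0$, then the left side equals
$\binom{a+2}2+\binom{b+2}2=\lfloor(r+3)^2/4\rfloor\ge s(r+3-s)$.
Thus $I_a\ne0$. Let $F$ be the greatest common divisor of the members of
$I_a$, and put $e=\deg F\le a$.

We claim that $F$ vanishes on $\Gamma$. Otherwise choose a point $P$ of
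$\Gamma'=\{Q\in\Gamma:F(Q)\ne0\}$. The members of the space $F^{-1}I_a$
vanish on $\Gamma'$ and have no common factor. Since $K$ is infinite,
this space contains two coprime polynomials, of degrees $k_1,k_2$ with
$1\le k_i\le a-e$. Their homogenizations define a finite scheme
$Z\subseteq\mathbb P^2$ containing $\Gamma'$. This scheme imposes
independent conditions on forms of degree $k_1+k_2-2$: the Koszul
resolution embeds $H^1(\mathcal I_Z(k_1+k_2-2))$ in
$H^2(\mathcal O_{\mathbb P^2}(-2))=0$. So some polynomial $g$ of degree
at most $2(a-e)-2$ vanishes on $\Gamma'\setminus\{P\}$ but not at $P$.
Now $\deg(Fg)\le2a-2\le r$, and $Fg$ is nonzero at exactly one point of
$\Gamma$. This contradicts \eqref{eq:CB} and proves the claim.

It follows that $I_k=FV_{k-e}$ for $k\le a$. Since $b\ge e-1$,
\[
h(k)=\binom{k+2}2-\binom{k-e+2}2=\frac{e(2k+3-e)}2\qquad(k=a,b).
\]
Thus \eqref{eq:hilbert} gives $e(r+3-e)<s(r+3-s)$. The function
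$u\mapsto u(r+3-u)$ is increasing for $u\le(r+3)/2$, and $e\le(r+1)/2$.
Therefore $e<s$.
\end{proof}

Following \cite{BG}, let $I(f)$ be the least value of $i+j$ for which
$\sum_{x\in\F}x^if(x)^j\ne0$.

\begin{corollary}\label{cor:BG}
If $s\ge2$ is an integer and $I(f)>(p-1)/s+s-2$, then the graph of $f$
lies on a curve of degree at most $s-1$.
\end{corollary}
\begin{proof}
For $s\ge p$, use the curve $y=f(x)$ with $\deg f\le p-1$. Let $s<p$ and
put $r=I(f)-1$. The hypothesis says that $s(r+3-s)\ge p$, and equality is
impossible because $p$ is prime. Apply Lemma~\ref{lem:CB} with all
weights equal to $1$.
\end{proof}

The conjecture of Ball and G\'acs asserts the same conclusion when
$I(f)>(p-1-2\epsilon)/s+s-2+\epsilon$, where $\epsilon\in\{0,1\}$ is a
parity term. For $s\ge2$ their hypothesis implies ours, so
Corollary~\ref{cor:BG} confirms the conjecture.

From here to the end of Section~\ref{sec:characters}, let $U$ be a
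noncollinear $p$-set, and assume that
\begin{equation}\label{eq:range}
t\ge2w^7,\qquad\text{where }w=p^{1/8}.
\end{equation}
By Lemma~\ref{lem:moments}, Lemma~\ref{lem:CB} applies to $U$ with
$r=t-1$. Taking $s=2$ gives $2t\le p$, which is the R\'edei--Megyesi
bound. Since $p$ is odd, we obtain $w>4$. Let $C$ be a curve over $K$ of
least degree containing $U$. It is reduced, and its degree $d$ is at
least $2$. Put
\[
m=t+2-d.
\]

\begin{lemma}\label{lem:curve}
One has $d\le3w/5$ and $1.98w^7\le m\le t$. Every irreducible component
of $C$ is defined over $\F$. A component of degree $e$ contains at least
$em$ points of $U$ that lie on no other component.
\end{lemma}
\begin{proof}
Put $s=\lfloor3w/5\rfloor+1$. Then $3w/5<s\le w$, and
\[
s(t+2-s)>\tfrac35w(2w^7-w)>w^8=p.
\]
Lemma~\ref{lem:CB} gives $d<s$, and the bounds on $d$ and $m$ follow.

Write the equation of $C$ as $F_1F_2=0$, where $F_1$ is irreducible of
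degree $e$. Put $\Gamma=\{P\in U:F_2(P)\ne0\}$. By the minimality of $d$,
the set $\Gamma$ is nonempty and lies on no curve of degree less than
$e$. By Lemma~\ref{lem:moments}, it satisfies \eqref{eq:CB} with
$c_P=F_2(P)$ and $r=t-1-(d-e)$. Lemma~\ref{lem:CB} now gives
$|\Gamma|\ge e(r+3-e)=em$. Finally, the curve $F_1=0$ shares at least
$em>e^2$ points with its Frobenius conjugate. By B\'ezout's theorem the
two curves coincide.
\end{proof}

\section{Projections and nonlinear components}\label{sec:projections}
In this section suppose that $C$ has a component $C_1$ of degree
$e\ge2$. We shall reach a contradiction in
Proposition~\ref{prop:lines}. Until then, lines and directions are taken
over $K$. The line through a point $P$ with direction $\sigma$ is denoted
by $P\sigma$.

Let $\cX$ be the nonsingular projective model of $C_1$. It is defined
over $\F$, and its genus $g$ satisfies $2g\le(e-1)(e-2)$. We call the
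points of $\cX$ \emph{places}. A place is \emph{finite} or
\emph{infinite} according as its centre on the projective closure of
$C_1$ is affine or lies on $\ell_\infty$. For an infinite place $z$, let
$i_z$ be the intersection multiplicity of $\ell_\infty$ with $C_1$ at
$z$. Then
\begin{equation}\label{eq:infinity}
\sum_{z\text{ infinite}}i_z=e.
\end{equation}
A nonconstant map $\cX\to\mathbb P^1$ of degree at most $e$ is separable
and tame, because $e<p$. By the Riemann--Hurwitz formula it has at most
$2g-2+2e\le e^2-e$ ramified places.

An affine line $\lambda(x,y)=0$, where $\deg\lambda=1$, is
\emph{special} if the function $\lambda$ on $\cX$ has a multiple zero or
vanishes at an infinite place. This function is nonconstant, since $C_1$
is not a line, and its degree is at most $e$. Hence each direction has at
most $(e^2-e)+e=e^2$ special lines.

For $P\in U$, let $\pi_P\colon\cX\to\ell_\infty$ be the projection from
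$P$. This is a nonconstant morphism defined over $\F$. Its degree $e_P$
is $e$ minus the multiplicity of $P$ on $C_1$, and it sends each infinite
place to its centre. Let $B_P\subseteq\ell_\infty$ be its set of branch
points, so that $|B_P|\le e^2$.

\begin{lemma}\label{lem:local}
Suppose that $P\sigma$ is not special, and let $\pi_P(z)=\sigma$. If $z$
is finite, then $\pi_P$ is unramified at $z$. If $z$ is infinite, then
its ramification index is at most $i_z$. If moreover $P\notin C_1$, then
$\pi_P^{-1}(\sigma)$ contains a finite place.
\end{lemma}
\begin{proof}
Choose coordinates in which $P$ is the origin and $\sigma$ is vertical.
Then $\pi_P$ is the function $x/y$, and $\sigma$ corresponds to the value
$0$. The ramification index at $z$ is $\ord_zx-\ord_zy$. If $z$ is
finite, then $\ord_zx\le1$ and $\ord_zy\ge0$. If $z$ is infinite, then
$\ord_zx\le0$ and $\ord_zy\ge-i_z$. For the last assertion, take any zero
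of $x$. It is a finite place, and $y$ does not vanish there when
$P\notin C_1$.
\end{proof}

Let $\Sigma$ be the set of points at infinity of the whole curve $C$, so
that $|\Sigma|\le d$. Call $P\in U$ \emph{good} if $P$ is a nonsingular
point of $C$ and every special line through $P$ with direction in
$\Sigma$ is a component of $C$. The curve $C$ has at most $d^2$ singular
points, and a line that is not a component contains at most $d$ points of
$U$. Hence all but at most
\begin{equation}\label{eq:notgood}
d^2+d\cdot e^2\cdot d\le2d^2e^2
\end{equation}
points of $U$ are good. A good point $P$ lies on just one component of
$C$, and $e_P\ge e-1$. In particular, at most one special line through
$P$ has direction in $\Sigma$, and if there is one, then $P\notin C_1$.

\begin{lemma}\label{lem:branch}
Let $P$ be good. Suppose that $\pi_P$ factors over $K$ as
$\cX\to\cY\xrightarrow{\psi}\ell_\infty$, where $\cY$ is a nonsingular
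projective curve and $k=\deg\psi\ge2$. Then $\psi$ has a branch point
outside $\Sigma$.
\end{lemma}
\begin{proof}
Suppose that all branch points of $\psi$ lie in $\Sigma$. Write $r_v$ for
the ramification index of $\psi$ at $v\in\cY$. Let $R$ be the set of $v$
for which $r_v\ge2$ and the line $P\psi(v)$ is not special. For $v\in R$,
every place of $\cX$ above $v$ is ramified for $\pi_P$, and so is
infinite by Lemma~\ref{lem:local}. The ramification indices of $\pi_P$ at
these places add up to $r_ve_P/k$. Lemma~\ref{lem:local} and
\eqref{eq:infinity} therefore give
\begin{equation}\label{eq:R}
\sum_{v\in R}r_v\le\frac{ke}{e_P}.
\end{equation}
Since $k<p$, the Riemann--Hurwitz formula gives
$\sum_{v\in\cY}(r_v-1)\ge2k-2$. Each fibre of $\psi$ contributes at most
$k-1$ to this sum.

Suppose first that no special line through $P$ has direction in $\Sigma$.
Then $R$ contains all the ramified points, so $|R|\ge2$ and
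$\sum_{v\in R}r_v\ge2k$. By \eqref{eq:R}, $2e_P\le e\le e_P+1$. This
contradicts $e_P\ge k\ge2$.

Otherwise there is exactly one such line, and $P\notin C_1$. Then
$e_P=e$, and we have
\[
\sum_{v\in R}(r_v-1)\ge k-1,\qquad\sum_{v\in R}r_v\le k.
\]
Hence $R$ consists of a single point $v$, and $r_v=k$. Every place above
the direction $\psi(v)$ then lies above $v$ and is infinite. This
contradicts the last assertion of Lemma~\ref{lem:local}.
\end{proof}

For $P,P'\in U$, consider the fibre product
\[
\cZ_{P,P'}=\{(z,z')\in\cX\times\cX:\pi_P(z)=\pi_{P'}(z')\}.
\]
It is the pullback of the diagonal of $\ell_\infty\times\ell_\infty$
under a finite map. Thus it is a divisor on $\cX\times\cX$, defined over
$\F$, and each of its components dominates $\ell_\infty$. It is reduced
because both projections are separable. Numerically it is the sum of
$e_P$ fibres of one ruling and $e_{P'}$ fibres of the other. By
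adjunction, its arithmetic genus is
\begin{equation}\label{eq:genus}
(e_P-1)(e_{P'}-1)+g(e_P+e_{P'})\le e^3-2e^2+1.
\end{equation}

\begin{lemma}\label{lem:pairs}
The curve $\cZ_{P,P'}$ is absolutely irreducible for all but at most
$2pd^3e^2$ pairs $(P,P')\in U\times U$.
\end{lemma}
\begin{proof}
Suppose that $P$ is good and $B_P\cap B_{P'}\subseteq\Sigma$. The two
projections define extensions $E$ and $E'$ of the function field
$E_0=K(\ell_\infty)$. Embed them in a common algebraic closure, and let
$\widetilde E$ be the Galois closure of $E'/E_0$. This extension is
unramified outside $B_{P'}$. Hence $E\cap\widetilde E$ is unramified
outside $B_P\cap B_{P'}$, and Lemma~\ref{lem:branch} gives
$E\cap\widetilde E=E_0$. Since $\widetilde E/E_0$ is Galois, $E$ and
$\widetilde E$ are linearly disjoint. Thus $E\otimes_{E_0}E'$ is a field,
and $\cZ_{P,P'}$ is irreducible over $K$.

We count the other pairs. Fix $P$ and $\sigma\in B_P\setminus\Sigma$. All
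places above $\sigma$ are finite, for each of our projections. If
$\sigma\in B_{P'}$, then Lemma~\ref{lem:local} shows that $P'\sigma$ is
special. There are at most $e^2$ special lines with direction $\sigma$,
and none is a component of $C$. So at most $e^2\cdot e^2\cdot d$ points
$P'$ satisfy $B_P\cap B_{P'}\not\subseteq\Sigma$. Together with
\eqref{eq:notgood}, this leaves at most
$p(2d^2e^2+de^4)\le2pd^3e^2$ pairs.
\end{proof}

\begin{proposition}\label{prop:lines}
The curve $C$ is a union of $d$ lines of $\AG(2,p)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:curve}, it suffices to exclude the component $C_1$.
Put $N=|\cX(\F)|$. By \ref{W1},
\begin{equation}\label{eq:N}
|N-p-1|\le(e-1)(e-2)w^4.
\end{equation}
In particular $N\le2p$. For each of the $p+1$ rational directions $\tau$,
define
\[
n_P(\tau)=|\{z\in\cX(\F):\pi_P(z)=\tau\}|,\qquad
S(\tau)=\sum_{P\in U}\bigl(n_P(\tau)-1\bigr).
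\]
We estimate $\sum_\tau S(\tau)^2$ in two ways.

Let $\tau\in T\setminus\Sigma$, and make $\tau$ vertical. For each
rational place $z$, we count the points $P\in U$ with $\pi_P(z)=\tau$.
There are none if $z$ is infinite. Let $z$ be finite, with centre $Q$. If
$Q\notin U$, there is exactly one such $P$, namely the point of $U$ on
$Q\tau$. If $Q\in U$, the only candidate is $P=Q$. In that case
$\pi_Q(z)=\tau$ requires
\[
\ord_z\bigl(x-x(Q)\bigr)>\ord_z\bigl(y-y(Q)\bigr)\ge1,
\]
so $z$ is one of the at most $e^2$ ramified places of $x$. By
Lemma~\ref{lem:curve}, at least $em-e^2$ points of $U$ are nonsingular
points of $C_1$, and each of them is the centre of a rational place.
Consequently
\[
S(\tau)\le N-(em-e^2)+e^2-p\le e^2w^4-em\le-\tfrac32ew^7.
\]
Here we used \eqref{eq:N}, $e\le3w/5$, $m\ge1.98w^7$, and $w>4$. Since
$|T\setminus\Sigma|\ge\frac32w^7$, we obtain
\begin{equation}\label{eq:lower}
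\sum_\tau S(\tau)^2>3e^2w^{21}.
\end{equation}

On the other hand, $\sum_\tau n_P(\tau)=N$ and
$\sum_\tau n_P(\tau)n_{P'}(\tau)=|\cZ_{P,P'}(\F)|$. Hence
\[
\sum_\tau S(\tau)^2
=\sum_{P,P'\in U}\bigl(|\cZ_{P,P'}(\F)|-2N+p+1\bigr).
\]
If $\cZ_{P,P'}$ is absolutely irreducible, then \ref{W1},
\eqref{eq:genus}, and \eqref{eq:N} bound the corresponding term by
\[
2(e^3-2e^2+1)w^4+2(e-1)(e-2)w^4\le2e^3w^4.
\]
Every term is at most $2ep$, because $|\cZ_{P,P'}(\F)|\le eN$. By
Lemma~\ref{lem:pairs} and $e\le d\le3w/5$,
\[
\sum_\tau S(\tau)^2\le2e^3w^{20}+4d^3e^3w^{16}
\le3e^3w^{20}\le\tfrac95e^2w^{21}.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

\section{Triple correlations and concurrent lines}\label{sec:lines}
Write $C=L_0\cup\dots\cup L_{d-1}$, with the lines numbered in any order.
By Lemma~\ref{lem:curve}, each line contains at least $m$ points of $U$
that lie on no other line of $C$. In particular, its direction is
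determined. Put $U_0=U\cap L_0$, and partition $U\setminus U_0$ into sets
$U_j\subseteq L_j$, where $1\le j\le d-1$. The sizes $u_j=|U_j|$ satisfy
\[
u_j\ge m,\qquad u_0+\dots+u_{d-1}=p.
\]
Choose coordinates in which $L_0$ is the line $y=0$, and identify $L_0$
with $\F$. For $j\ge1$, let $o_j\in\F\cup\{\infty\}$ be the point where
$L_j$ meets $L_0$ in the projective plane. Put
$\Omega=\F\setminus\{o_1,\ldots,o_{d-1}\}$, so that
$|U_0\cap\Omega|\ge m$. For $j\ge1$ and $x\in L_0$, define
\[
G_j(x)=\frac1t\,
\bigl|\{Q\in U_j:\text{the line joining $x$ to $Q$ has direction in }T\}\bigr|.
\]
Each of the $t$ lines through $x$ with direction in $T$ contains exactly
one point of $U$. This point is $x$ if $x\in U_0$, and it lies off $L_0$
otherwise. Therefore
\begin{equation}\label{eq:partition}
1_{U_0}=1-\sum_{j=1}^{d-1}G_j,\qquad
G_j=0\text{ on }U_0\quad(1\le j\le d-1).
\end{equation}

\begin{lemma}\label{lem:expansion}
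On $\Omega$, the function $G_j$ is a linear combination of characters
based at $o_j$. The coefficient $\gamma_j$ of the trivial character is at
least $u_j/p$, and the absolute values of all the coefficients add up to
at most $u_j/m$.
\end{lemma}
\begin{proof}
Represent each direction in $T$ by a vector $(\tau,1)$, and regard $T$ as
a subset of $\F$. The line through $(a,b)$ with direction $\tau$ meets
$L_0$ at $a-\tau b$.

If $o_j\ne\infty$, then $L_j$ has an equation $x=o_j+sy$ with
$s\notin T$. For $(a,b)\in U_j$ we have $b\ne0$ and
$a-\tau b=o_j+(s-\tau)b$. Thus $tG_j(x)$ counts the representations of
$x-o_j$ as a product of an element of $s-T$ and the ordinate of a point
of $U_j$. If $o_j=\infty$, then $L_j$ is a line $y=b$ with $b\ne0$. In
this case $tG_j(x)$ counts the representations of $x$ as a sum of an
element of $-bT$ and the abscissa of a point of $U_j$.

In either case $tG_j$ is the convolution of two indicator functions, of
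sets of sizes $t$ and $u_j$, in an abelian group $A$ of order $p-1$ or
$p$. In its Fourier expansion the trivial character has coefficient
$tu_j/|A|$. By the Cauchy--Schwarz inequality and Parseval's identity,
the absolute values of the coefficients add up to at most $\sqrt{tu_j}$.
Divide by $t$, and note that
$\sqrt{u_j/t}\le\sqrt{u_j/m}\le u_j/m$.
\end{proof}

\begin{proposition}\label{prop:concurrent}
The lines of $C$ pass through a common affine point $O$, and $O\in U$.
\end{proposition}
\begin{proof}
Suppose that the lines have no common point in the projective plane.
Number them so that $L_2$ does not pass through the intersection of $L_0$
and $L_1$. Then $o_1\ne o_2$. Consider
\[
\Lambda=\sum_{x\in\Omega}1_{U_0}(x)
\bigl(G_1(x)-\gamma_1\bigr)\bigl(G_2(x)-\gamma_2\bigr).
\]
Since $G_1$ and $G_2$ vanish on $U_0$,
\begin{equation}\label{eq:Lambda}
\Lambda=|U_0\cap\Omega|\,\gamma_1\gamma_2\ge\frac{mu_1u_2}{p^2}.
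\end{equation}

Now replace $1_{U_0}$ by $1-\sum_jG_j$, as in \eqref{eq:partition}, and
expand all three factors using Lemma~\ref{lem:expansion}. This writes
$\Lambda$ as a combination of sums
$\sum_{x\in\Omega}\theta(x)\theta_1(x)\theta_2(x)$. Here $\theta_1$ and
$\theta_2$ are nontrivial characters based at $o_1$ and $o_2$, while
$\theta$ is a possibly trivial character based at some $o_j$. Because
$o_1\ne o_2$, the factor $\theta$ cancels at most one of
$\theta_1,\theta_2$. On $\Omega$, their product is therefore a product of
nontrivial characters based at one, two, or three distinct points. By
\ref{W2}, each sum has absolute value at most $2\sqrt p+d\le3\sqrt p$.
Hence
\[
\Lambda\le\Bigl(1+\sum_{j\ge1}\frac{u_j}m\Bigr)\frac{u_1u_2}{m^2}\cdot3\sqrt p
\le\frac{3p^{3/2}u_1u_2}{m^3}.
\]
Comparison with \eqref{eq:Lambda} gives $m^4\le3p^{7/2}=3w^{28}$,
contrary to $m\ge1.98w^7$.

Thus the lines have a common point $O$. If $O\in\ell_\infty$, write them
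as $y=b_j$, and apply Lemma~\ref{lem:moments} to $\prod_{j\ge1}(y-b_j)$.
This gives $u_0\prod_{j\ge1}(b_0-b_j)=0$ in $\F$, which is impossible
since $0<u_0<p$. So $O$ is affine. For $\tau\in T$, the line $O\tau$
contains a point of $U$ and meets $C$ only at $O$. Hence $O\in U$.
\end{proof}

\section{Multiplicative characters modulo \texorpdfstring{$p$}{p}}
\label{sec:characters}
Take any coordinates in which $U$ is the graph of a function $f$, and
translate $O$ to the origin. The lines of $C$ have equations $y=s_jx$,
which we now number by $1\le j\le d$. We obtain a partition of $\F^*$
into nonempty sets $X_1,\ldots,X_d$ such that
\[
f(0)=0,\qquad f(x)=s_jx\quad(x\in X_j).
\]
For a character $\chi$ of a finite abelian group and a subset $X$, write
$\chi(X)=\sum_{x\in X}\chi(x)$.

For each $\tau\in T$, let $\alpha_\tau x+\beta_\tau y=0$ be an equation
over $\F$ of the line $O\tau$, and put
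$\lambda_{\tau j}=\alpha_\tau+\beta_\tau s_j\in\F^*$. The form
$\alpha_\tau x+\beta_\tau y$ maps $U\setminus\{O\}$ bijectively onto
$\F^*$. In other words, the sets $\lambda_{\tau j}X_j$ partition $\F^*$.
Every nontrivial character $\chi$ of $\F^*$ therefore satisfies
\begin{equation}\label{eq:system}
\sum_{j=1}^d\chi(\lambda_{\tau j})\,\chi(X_j)=0\qquad(\tau\in T).
\end{equation}
We find the rank of this system by reducing it modulo a suitable prime
above $p$. The same device occurs in proofs of Chebotar\"ev's theorem on
the minors of the Fourier matrix; see \cite{Frenkel}.

\begin{lemma}\label{lem:order}
If $\chi$ has order $n>(p-1)/t$, then $\chi(X_j)=0$ for every $j$.
\end{lemma}
\begin{proof}
Put $k_0=(p-1)/n$, so that $k_0<t$. We first find an integer $k=vk_0$
with
\[
\gcd(v,n)=1,\qquad d\le k<t.
\]
If $k_0\ge d$, take $v=1$. Suppose that $k_0<d$. By Bertrand's postulate,
the interval $(w,2^8w]$ contains at least eight primes. Their product
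exceeds $p$, so one of them does not divide $p-1$. Let $v$ be such a
prime. Then $d<w<k\le2^8w^2<2w^7\le t$, since $w>4$.

Let $\gamma$ generate $\F^*$, and put $\zeta=\chi(\gamma)$, a primitive
$n$th root of unity. The element $\gamma^k$ also has order $n$, so it is
a root in $\F$ of the $n$th cyclotomic polynomial. Hence there is a ring
homomorphism $\Z[\zeta]\to\F$ with $\zeta\mapsto\gamma^k$. It sends
$\chi(x)$ to $x^k$ for every $x\in\F^*$, and so it sends the matrix of
\eqref{eq:system} to $(\lambda_{\tau j}^k)$.

The latter matrix has rank $d$. Indeed, suppose that
$\sum_jb_j\lambda_{\tau j}^k=0$ for all $\tau\in T$, where $b_j\in\F$.
The binary form $\sum_jb_j(\alpha+\beta s_j)^k$ then has $t>k$ projective
zeros, so it is zero. Since $k<p$, this gives $\sum_jb_js_j^i=0$ for
$0\le i\le k$. The $s_j$ are distinct and $k\ge d$, so all $b_j$ vanish.

Some $d\times d$ minor of $(\chi(\lambda_{\tau j}))$ thus has nonzero
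image in $\F$, and is itself nonzero. The character $\chi$ is nontrivial,
so \eqref{eq:system} proves the lemma.
\end{proof}

\section{Completion and the spectrum of direction numbers}
\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $O$ be the point given by Proposition~\ref{prop:concurrent}, and use
the notation of Section~\ref{sec:characters}. Let $\omega$ be a character
of $\F^*$ of order $p-1$. If $\gcd(k,p-1)<t$, then $\omega^{-k}$ has
order greater than $(p-1)/t$, so $\omega^{-k}(X_j)=0$ by
Lemma~\ref{lem:order}. As in the proof of that lemma, there is a ring
homomorphism to $\F$ sending $\omega(x)$ to $x$ for all $x\in\F^*$.
Applying it, we obtain
\begin{equation}\label{eq:powers}
\sum_{x\in X_j}x^{-k}=0\qquad\text{whenever }\gcd(k,p-1)<t.
\end{equation}
In particular, \eqref{eq:powers} holds for $1\le k\le t-1$. If
$|X_j|\le t-1$, this contradicts the nonvanishing of a Vandermonde
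determinant. Hence $|X_j|\ge t$ for every $j$, which proves (i).

Write $f(x)/x=\sum_{k=0}^{p-2}c_kx^k$ on $\F^*$. Then
\[
c_k=-\sum_{x\in\F^*}\frac{f(x)}x\,x^{-k}
=-\sum_{j=1}^ds_j\sum_{x\in X_j}x^{-k},
\]
and (ii) follows from \eqref{eq:powers}.
\end{proof}

We now drop the assumption \eqref{eq:range}. Let $f$ be any cyclotomic
function, let $n$ be its least index, and let $s_1,\ldots,s_d$ be the
distinct values of $f(x)/x$ on $\F^*$. Fix a surjective homomorphism
$\ind\colon\F^*\to\Z_n$. There is a partition $\cA=(A_1,\ldots,A_d)$ of
$\Z_n$ such that $f(x)=s_jx$ whenever $\ind x\in A_j$. By the minimality
of $n$, it is a pattern. Conversely, every pattern of index $n$ arises in
this way for every prime $p\equiv1\pmod n$. The following count is
standard.

\begin{lemma}[cf.~\cite{Gacs99,HM}]\label{lem:count}
The graph of $f$ has $t=\rho(\cA)p+O_n(\sqrt p)$ undetermined directions,
with an effective implied constant. If $d=2$, then $\rho(\cA)=1/n$ and
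$t=(p-1)/n$.
\end{lemma}
\begin{proof}
A slope $\tau\in\F\setminus\{s_1,\ldots,s_d\}$ is undetermined exactly
when $f(x)-\tau x$ is a permutation. This happens exactly when the sets
$\ind(s_j-\tau)+A_j$ are pairwise disjoint. By orthogonality of
characters and \ref{W2}, the vector $(\ind(s_j-\tau))_{j}$ takes each
value in $\Z_n^d$ for $p/n^d+O(d\sqrt p)$ slopes $\tau$. Only $d+1$
directions remain, and $d\le n$. This proves the first assertion.

Let $d=2$. The sets $\lambda_1+A_1$ and $\lambda_2+A_2$ are disjoint
exactly when $\lambda_1-\lambda_2$ fixes $A_1$, and hence also $A_2$.
This means that $\lambda_1=\lambda_2$, so $\rho(\cA)=1/n$. The slopes
$s_1,s_2$ are determined. The map $\tau\mapsto(s_1-\tau)/(s_2-\tau)$
sends the other directions bijectively onto $\F^*$, with
$\infty\mapsto1$. The undetermined directions correspond to the kernel of
$\ind$.
\end{proof}

\begin{lemma}\label{lem:rho}
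Every pattern $\cA$ of index $n$ satisfies $0<\rho(\cA)\le1/n$.
\end{lemma}
\begin{proof}
The zero vector shows that $\rho(\cA)>0$. Let $\chi_1,\ldots,\chi_r$ be
the nontrivial characters $\chi$ of $\Z_n$ for which some $\chi(A_j)$ is
nonzero. Put $H_0=\Z_n$ and $H_i=H_{i-1}\cap\ker\chi_i$. By Fourier
inversion, $H_r$ fixes every part of $\cA$, so $H_r=\{0\}$.

Let $W_i$ be the set of $(\lambda_1,\ldots,\lambda_d)\in\Z_n^d$
satisfying
\[
\sum_{j=1}^d\chi_l(\lambda_j)\chi_l(A_j)=0\qquad(1\le l\le i),
\]
so that $W_0=\Z_n^d$. If the sets $\lambda_j+A_j$ are pairwise disjoint,
then they partition $\Z_n$, and the vector belongs to $W_r$.

Given $i\ge1$, choose $j$ with $\chi_i(A_j)\ne0$, and let $H_{i-1}$ act
on $\Z_n^d$ by translating the $j$th coordinate. The set $W_{i-1}$ is a
union of orbits. Within one orbit, the $i$th equation prescribes the
value of $\chi_i(\lambda_j)$, so it has at most $|H_i|$ solutions. Thus
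$|W_i|\le|W_{i-1}|\,|H_i|/|H_{i-1}|$. Multiplying these inequalities
gives $|W_r|\le n^d/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
A line is affinely equivalent to a cyclotomic graph of index one, so let
$U$ be noncollinear. We have $t>\varepsilon p$, and
Theorem~\ref{thm:main} applies once $p\ge(2/\varepsilon)^8$. Hence $U$ is
affinely equivalent to the graph of a sum of cyclotomic functions of
indices at most $1/\varepsilon$. This sum is cyclotomic, and its least
index $n$ is at most
$\operatorname{lcm}(1,\ldots,\lfloor1/\varepsilon\rfloor)$. By
Lemmas~\ref{lem:count} and~\ref{lem:rho},
\[
\varepsilon p<\frac pn+O_\varepsilon(\sqrt p).
\]
For large $p$, this excludes $n\ge\lfloor1/\varepsilon\rfloor+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Suppose that $|D_U|/p$ tends to $\delta<1$ along a sequence with
$p\to\infty$. By Theorem~\ref{thm:dense}, the sets are eventually
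cyclotomic graphs of bounded index. Some pattern $\cA$ then occurs
infinitely often, and Lemma~\ref{lem:count} gives $\delta=1-\rho(\cA)$.
Conversely, Dirichlet's theorem and Lemma~\ref{lem:count} show that every
number $1-\rho(\cA)$ is a limit. These numbers include $1-1/n$ for every
$n$, so $1$ is a limit too. By Lemma~\ref{lem:rho}, only finitely many of
them lie below any given $\delta<1$. They therefore form an increasing
sequence tending to $1$.

To find its first terms, note that $\rho(\cA)>1/6$ requires $n\le5$. The
pattern with one part has $\rho=1$, and those with two parts have
$\rho=1/n$. Let $3\le d\le n\le5$. If at most one part is not a
singleton, then placing a largest part first shows that
$\rho=(d-1)!/n^{d-1}$. This is $2/9$ for $n=d=3$, and at most $1/8$ in
the other cases. The only remaining possibility is $n=5$, with parts of
sizes $2,2,1$. After the first pair is placed, the singleton has three
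possible positions, and then the second pair has at most one. Hence
$\rho\le3/25<1/8$. The values of $\rho$ that are at least $1/6$ are
therefore
\[
1,\quad\frac12,\quad\frac13,\quad\frac14,\quad\frac29,\quad
\frac15,\quad\frac16.
\]
Finally, let $|D_U|\le0.83p$, with $p$ large. Theorem~\ref{thm:dense}
gives $n\le5$, and Lemma~\ref{lem:count} gives $\rho(\cA)>1/8$. The
preceding list of cases, together with Lemma~\ref{lem:count}, yields (i)
and (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Such a set would be noncollinear, with $t>2p^{7/8}$ and $t>(p-1)/\nu$.
The only exponents allowed in Theorem~\ref{thm:main}(ii) are then $k=0$
and $k=(p-1)/2$. So $U$ is affinely equivalent to a cyclotomic graph of
least index two. Lemma~\ref{lem:count} gives $|D_U|=(p+3)/2$, a
contradiction.
\end{proof}

\begin{remark*}
The exponent $7/8$ in Theorem~\ref{thm:main} cannot be replaced by any
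number below $1/2$. Let $H\le\F^*$ have order $k$, where
$3\le k\le\sqrt p$. Since $|H-H|\le k^2-k+1<p$, we may choose
$c\in\F\setminus(H-H)$. Then $H$ and $c+H$ are disjoint, and
\[
U=\{(x,0):x\notin H\cup(c+H)\}\cup\bigl(\{0,c\}\times H\bigr)
\]
is a noncollinear $p$-set. For every $h\in H$, the form $x+hy$ maps $U$
bijectively onto $\F$. Hence $t\ge k$. Given $O\in U$, choose
$Q\in\{0,c\}\times H$ whose abscissa differs from that of $O$. The line
$OQ$ is none of the three lines $y=0$, $x=0$, $x=c$ that cover $U$. It
therefore contains at most two points of $U\setminus\{O\}$, and
conclusion (i) fails. For every $\eta>0$, the Bombieri--Vinogradov
theorem provides infinitely many primes $p$ for which $p-1$ has a divisor
$k$ with $2p^{1/2-\eta}\le k\le\sqrt p$.
\end{remark*}

\section*{Declaration on the use of AI}
This manuscript was written by Claude, an AI system made by Anthropic.
None of the proofs relies on a computer calculation.

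\begin{thebibliography}{99}
\small
\bibitem{AP} Y. Aubry and M. Perret, A Weil theorem for singular curves,
in \emph{Arithmetic, Geometry and Coding Theory (Luminy, 1993)},
de Gruyter, Berlin, 1996, 1--7.
\bibitem{Ball} S. Ball, The number of directions determined by a function
over a finite field, \emph{J. Combin. Theory Ser. A} 104 (2003),
341--350.
\bibitem{BG} S. Ball and A. G\'acs, On the graph of a function over a
prime field whose small powers have bounded degree,
\emph{European J. Combin.} 30 (2009), 1575--1584.
\bibitem{Banerjee} I. Banerjee, Error terms for the motives of
discriminant complements and a Cayley--Bacharach theorem,
arXiv:2403.07272.
\bibitem{BBBSS} A. Blokhuis, S. Ball, A. E. Brouwer, L. Storme, and
T. Sz\H onyi, On the number of slopes of the graph of a function defined
on a finite field, \emph{J. Combin. Theory Ser. A} 86 (1999), 187--196.
\bibitem{Csajbok} B. Csajb\'ok, Functions determining $(q+3)/2$
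directions over the finite field with $q$ elements, arXiv:2610.31516.
\bibitem{DeBeule} J. De Beule, Direction problems in affine spaces,
arXiv:1409.6960.
\bibitem{DLZ} H. Deng, W. Li, and W. Zhang, The strong cylinder
conjecture and R\'edei's factorization conjecture in three dimensions,
arXiv:2611.11414.
\bibitem{EP} Ph. Ellia and Ch. Peskine, Groupes de points de
$\mathbf P^2$: caract\`ere et position uniforme, in \emph{Algebraic
Geometry (L'Aquila, 1988)}, Lecture Notes in Math. 1417, Springer, 1990,
111--116.
\bibitem{Frenkel} P. E. Frenkel, Simple proof of Chebotar\"ev's theorem
on roots of unity, arXiv:math/0312398.
\bibitem{Gacs99} A. G\'acs, On the number of directions determined by a
point set in $\AG(2,p)$, \emph{Discrete Math.} 208/209 (1999), 299--309.
\bibitem{Gacs03} A. G\'acs, On a generalization of R\'edei's theorem,
\emph{Combinatorica} 23 (2003), 585--598.
\bibitem{GLS} A. G\'acs, L. Lov\'asz, and T. Sz\H onyi, Directions in
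$\AG(2,p^2)$, \emph{Innov. Incidence Geom.} 6/7 (2008), 189--201.
\bibitem{HM} N. V. Harrach and Cs. Mengy\'an, Minimal blocking sets in
$\operatorname{PG}(2,q)$ arising from a generalized construction of
Megyesi, \emph{Innov. Incidence Geom.} 6/7 (2008), 211--226.
\bibitem{HB} D. R. Heath-Brown, Artin's conjecture for primitive roots,
\emph{Quart. J. Math. Oxford} (2) 37 (1986), 27--38.
\bibitem{LP} A. F. Lopez and G. P. Pirola, On the curves through a
general point of a smooth surface in $\mathbb P^3$, \emph{Math. Z.} 219
(1995), 93--106.
\bibitem{LS} L. Lov\'asz and A. Schrijver, Remarks on a theorem of
R\'edei, \emph{Studia Sci. Math. Hungar.} 16 (1981), 449--454.
\bibitem{Redei} L. R\'edei, \emph{Lacunary Polynomials over Finite
Fields}, North-Holland, Amsterdam, 1973.
\bibitem{Sziklai} P. Sziklai, Equality in the direction bound over prime
fields, arXiv:2611.12055.
\bibitem{Szonyi} T. Sz\H onyi, Combinatorial problems for abelian groups
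arising from geometry, \emph{Period. Polytech. Transportation Engrg.} 19
(1991), 91--100.
\bibitem{Weil} A. Weil, On some exponential sums,
\emph{Proc. Nat. Acad. Sci. U.S.A.} 34 (1948), 204--207.
\end{thebibliography}
\end{document}
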